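\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restateA}{Theorem~\ref{thm:fill}}
\newtheorem*{restateB}{Theorem~\ref{thm:tight}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Int}{\operatorname{int}}

\title[Fillable contact 5-manifolds and tight contact structures]{Fillable contact 5-manifolds and\\ tight contact structures in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{contact structure; open book; symplectic filling; Stein 4-manifold; tightness}
\subjclass[2020]{Primary~57R17, Secondary~53D35, 57R65}

\begin{document}

\begin{abstract}
We prove that every almost contact structure on a closed 5-manifold is homotopic to a strongly symplectically fillable contact structure. The filling can be chosen exact when the first Chern class vanishes, so every closed spin 5-manifold bounds a Liouville domain. We also prove that, in each odd dimension at least five, every almost contact structure on a closed manifold is homotopic to a tight contact structure. Both proofs start from a contact open book with arbitrary monodromy and replace the neighborhood of its binding.
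\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We study contact open books with Stein pages and arbitrary monodromies. By Giroux \cite{Gi}, they describe all closed contact manifolds. If the monodromy is the identity, the contact manifold has a subcritical Stein filling. Ding-Geiges-van Koert \cite{DGV} investigated this case in dimension five, and Yasui \cite{Y} used it to distinguish smooth structures on the pages. Yasui's argument rests on a rigidity phenomenon of dimension four: by the adjunction inequality, the Stein structures on a compact 4-manifold realize only finitely many Chern classes. Dimension three is similarly rigid. There are closed oriented 3-manifolds with no fillable contact structure (Lisca \cite{Li}), and even with no tight one (Etnyre-Honda \cite{EH}).

It is a basic problem whether any such restriction survives in higher dimensions. Casals-Pancholi-Presas \cite{CPP} in dimension five, and Borman-Eliashberg-Murphy \cite{BEM} in general, showed that every almost contact structure is homotopic to a contact structure, but their structures are overtwisted. Geiges \cite{Ge} had earlier constructed Stein fillable structures on all simply connected almost contact 5-manifolds. Bowden-Crowley-Stipsicz \cite{BCS1,BCS2} determined which almost contact structures are Stein fillable, and found many that are not, already in dimension five. Outside the Stein fillable classes, tight or fillable structures have been obtained on special manifolds, notably products with tori and certain solvmanifolds (\cite{Bo}, \cite{MNW}, \cite{BGM}, \cite{AZ}). As far as we know, the general existence problems have remained open.

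In this paper we solve the problem for fillable structures in dimension five. Manifolds are oriented, and contact structures are positive and cooriented.

\begin{theorem}\label{thm:fill}
Every almost contact structure $J$ on a closed connected 5-manifold $Y$ is homotopic to a strongly symplectically fillable contact structure. If $c_1(J)=0$, or if $c_1(J)\colon \pi_2(Y)\to\mathbb{Z}$ is surjective, then $J$ is homotopic to a Liouville fillable contact structure.
\end{theorem}

\begin{remark}
$(1)$ There is no assumption on the fundamental group. For example, $T^5$ and all other closed spin 5-manifolds bound Liouville domains (Corollary~\ref{cor:five}).\\
$(2)$ Neither `strongly' nor `Liouville' can be replaced by `Stein' (Proposition~\ref{prop:notStein}).
\end{remark}

For the proof, we embed the Stein page of an open book of $Y$ into a closed Lefschetz fibration that retracts onto it. We form a circle bundle over a large finite cover of this 4-manifold and insert the monodromy. The product of the resulting 5-manifold with an interval turns out to be a Liouville domain, and contact surgery converts one of its two boundary components into $Y$.

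We moreover solve the problem for tight structures in all dimensions.

\begin{theorem}\label{thm:tight}
Every almost contact structure on a closed connected manifold $Y$ of dimension $2n+1\geq 5$ is homotopic to a tight contact structure $\xi$. One can choose $\xi$ so that $(Y,\xi)$ and all of its finite covers have non-zero contact homology.
\end{theorem}

\begin{remark}
$(1)$ Together with \cite{BEM}, this shows that each homotopy class contains both a tight and an overtwisted contact structure.\\
$(2)$ If $\pi_1(Y)$ is residually finite, then $\xi$ is universally tight, since an overtwisted disk in the universal cover would embed into a finite cover.\\
$(3)$ We do not know whether these structures can be chosen fillable when $n\geq 3$.
\end{remark}

The key to this theorem is Proposition~\ref{prop:hyper}. It says that every closed contact manifold is the concave end, and a retract, of a Liouville cobordism whose convex end has no contractible Reeb orbits.

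\section{Symplectic fillings and contact surgery}\label{sec:fillings}
This section collects the facts we need about cobordisms. Our general reference is \cite{CE}.

A \textit{Liouville cobordism} from $Y_-$ to $Y_+$ is a compact manifold $V$ with $\partial V=Y_+\sqcup(-Y_-)$ and a 1-form $\lambda$, such that $d\lambda$ is symplectic and $\lambda$ restricts to positive contact forms on $Y_\pm$. The last condition means that the Liouville vector field points inward along $Y_-$ and outward along $Y_+$. If $Y_-$ is empty, we call $V$ a \textit{Liouville domain} and $\lambda$ a \textit{Liouville form}. The boundary may be disconnected. Stein domains and Weinstein cobordisms are examples. If $\lambda$ is required to exist only near the boundary, we obtain the notions of a \textit{strong filling} ($Y_-=\emptyset$) and a \textit{symplectic cap} ($Y_+=\emptyset$). Such pieces can be glued along contactomorphic boundaries, after rescaling and inserting part of a symplectization. Corners whose faces are transverse to the Liouville field can be rounded.

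\begin{theorem}[Conway-Etnyre \cite{CoE}, Lazarev \cite{La}]\label{thm:cap}
Every closed contact manifold has a symplectic cap.
\end{theorem}

Up to homotopy, an almost contact structure on $Y$ is a complex structure on $TY\oplus\mathbb{R}$, so it determines a stable complex structure. The next statement is a form of the surgery theorem of Bowden-Crowley-Stipsicz. We recall the argument, since our formulation differs slightly from theirs.

\begin{theorem}[cf.\ \cite{BCS1}]\label{thm:surgery}
Let $(Y,J)$ be a closed connected almost contact manifold and $(Y',\xi')$ a closed contact manifold, both of dimension $2n+1\geq 5$. Let $U$ be a stably complex bordism between them. Suppose that the stable complex tangent bundle of $U$ is the pullback of a stable complex bundle by a map $f\colon U\to B$, and that $f|_Y$ is $n$-connected. Then there is a Weinstein cobordism $W$ from $(Y',\xi')$ to $(Y,\xi)$, where $\xi$ is homotopic to $J$. The map $f|_Y$ extends over $W$.
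\end{theorem}

\begin{proof}
Bordism over $B$ is a symmetric relation, so we may regard $U$ as going from $Y'$ to $Y$. We first make $(U,Y)$ $n$-connected by interior surgeries compatible with $f$ and the bundle data (cf.\ \cite{Kr}).

Surgeries on 0-spheres make $U$ connected. Suppose that $(U,Y)$ is $(i-1)$-connected, where $1\leq i\leq n$. Then finitely many elements of $\pi_i(U,Y)$ have to be killed. Since $f|_Y$ is injective on $\pi_{i-1}$ and surjective on $\pi_i$, they are represented by embedded $i$-spheres that are null-homotopic in $B$. We can perform compatible surgeries on these spheres. The dual handles have index at least $n+2$, so the new pair is $i$-connected.

Let $W$ be the result. By \cite{Wa}, it has a handle decomposition on $Y$ with no handles of index at most $n$. Thus it is built on $Y'$ from handles of index at most $n+1$. Its stable complex structure therefore comes from an almost complex structure extending $\xi'\oplus\mathbb{C}$. Eliashberg's theorem (\cite{E}, Theorem~13.1 in \cite{CE}) makes $W$ a Weinstein cobordism.

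The contact structure induced on $Y$ is stably homotopic to $J$. By obstruction theory, the two differ by connected sum with a stably trivial almost contact structure on $S^{2n+1}$. Every such structure is Stein fillable by the filling theorem of \cite{BCS1}, and a boundary sum with its filling corrects the difference.
\end{proof}

We will also use the following standard fact. The homotopy fiber of $BU\to B\mathrm{Spin}^c$ is 5-connected. Hence, on a manifold homotopy equivalent to a 5-complex, stable complex structures correspond bijectively to $\mathrm{Spin}^c$ structures.

Tightness will be detected by contact homology $CH(Y,\xi)$, a unital $\mathbb{Q}$-algebra constructed by Pardon \cite{Pa}. A Liouville cobordism induces a unital homomorphism $CH(Y_+)\to CH(Y_-)$. Moreover, $CH$ vanishes for overtwisted structures (\cite{BvK} and \cite{CMP}, cf.\ \cite{Pa}). The lemma below is well known.

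\begin{lemma}\label{lem:CH}
Suppose that there is a Liouville cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, and that some contact form $\alpha$ for $\xi_-$ has no contractible closed Reeb orbit. Then $CH(Y_+,\xi_+)\neq 0$, and hence $\xi_+$ is tight.
\end{lemma}

\begin{proof}
Otherwise $CH(Y_-,\xi_-)=0$. Fix a non-degenerate contact form $\alpha_0>\alpha$. In its chain algebra, $1$ is the boundary of an element of some finite action $a$. Take non-degenerate forms $\alpha_j<\alpha_0$ converging smoothly to $\alpha$. Cobordism maps do not increase action, so for each $\alpha_j$ the unit is the boundary of an element of action at most $a$. Thus some orbit of $\alpha_j$ of period at most $a$ has a constant term in its differential, and this orbit is contractible. A subsequence of these orbits converges to a contractible orbit of $\alpha$, a contradiction.
\end{proof}

\section{Contact open books}\label{sec:books}
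Here we fix our notation for open books, referring to \cite{Gi} and \cite{DGV} for details. We write $S^1=\mathbb{R}/2\pi\mathbb{Z}$.

Let $(F,\lambda)$ be a Liouville domain, and let $\varphi$ be a symplectomorphism supported in its interior. Let $\theta\colon T(F,\varphi)\to S^1$ be the mapping torus. Interpolating between $\lambda$ and $\varphi^*\lambda$, we obtain a 1-form $\lambda_\varphi$ on $T(F,\varphi)$ that equals $\lambda$ near $\partial F\times S^1$ and whose differential restricts to $d\lambda$ on each fiber. For large $K$, the form $\lambda_\varphi+K\,d\theta$ is a positive contact form, and $\lambda_\varphi-K\,d\theta$ is a negative one.

Let $\beta_0$ be the radial Liouville form on the disk $D^2$ that equals $d\theta$ on the boundary. The \textit{contact open book} $(F,\varphi)$ is
\begin{equation*}
\bigl(T(F,\varphi),\ \lambda_\varphi+K\,d\theta\bigr)\cup\bigl(\partial F\times D^2,\ \lambda|_{\partial F}+K\beta_0\bigr),
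\end{equation*}
with the corner rounded. Up to contactomorphism, it depends neither on $K$ nor on the scale of $\lambda$.

\begin{theorem}[Giroux, Giroux-Mohsen \cite{Gi}, cf.\ \cite{HH}]\label{thm:Giroux}
Every closed connected contact manifold of dimension at least three is contactomorphic to a contact open book whose page is a Stein domain.
\end{theorem}

By \cite{BEM}, every almost contact structure on a closed connected manifold is therefore represented by such an open book, which is overtwisted in general.

\section{Fillable contact structures on 5-manifolds}\label{sec:five}
In this section we prove Theorem~\ref{thm:fill}. We prepare two constructions and then combine them to obtain Liouville domains with two boundary components. The first such domains were found by McDuff \cite{Mc}, and examples in all dimensions by Massot-Niederkr\"uger-Wendl \cite{MNW}.

\subsection{Closing the base of a fibration}
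Our first lemma closes up the base of a fibration while keeping the symplectic form exact. Each handle of the base contributes a Poisson bracket to the curvature of a connection. The same mechanism underlies Bourgeois' contact structures \cite{Bo}, and it is related to the use of commutators by Kotschick-Morita \cite{KM}.

We need a version with parameters. Let the circle act on a manifold $Q$, and on $S^5$ by the Hopf action. A smooth family of forms or functions on $Q$ parametrized by $z\in S^5$ is called \textit{equivariant} if it is preserved by the diagonal action on $Q\times S^5$.

\begin{lemma}\label{lem:close}
Let $\{\lambda_z\}$ be an equivariant family of Liouville forms on a compact $2m$-manifold $Q$, and let $K>0$. Then there are a compact connected surface $S$ of positive genus with connected boundary and an equivariant family $\{\Lambda_z\}$ of 1-forms on $Q\times S$ with the following properties.
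\begin{enumerate}
\item $\Lambda_z$ restricts to $\lambda_z$ on each $Q\times\{pt\}$, and $d\Lambda_z$ is a symplectic form inducing the product orientation.
\item $\Lambda_z$ is a positive contact form on $\partial Q\times S$.
\item $\Lambda_z=\lambda_z+Ke^\rho d\psi$ near $Q\times\partial S$, where $(\rho,\psi)\in[0,1)\times S^1$ are oriented coordinates on a collar of $\partial S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We mostly omit $z$ from the notation. Put $\omega=d\lambda$. The flow of the Liouville field $Z$ gives a collar $[-1,0]\times\partial Q$ on which $\lambda=e^t\alpha$. Call a function $f$ \textit{homogeneous} if $Zf=f$ near $\partial Q$. Let $\tau$ be a positive non-decreasing function of $t$ that equals $e^t$ near $t=0$ and is constant near $t=-1$. Extend it constantly over $Q$.

We first find equivariant families of homogeneous functions $f_i,g_i$ such that
\begin{equation}\label{eq:sum}
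\tau\lambda=\sum_{i=1}^N f_i\,dg_i .
\end{equation}
Write $\alpha=\sum y_j\,dx_j$ for some functions $x_j,y_j$ on $\partial Q$. Near $\partial Q$ we have
\begin{equation*}
\tau\lambda=\sum_j e^ty_j\,d(e^tx_j)-\sum_j e^tx_jy_j\,d(e^t).
\end{equation*}
Cut these functions off away from $\partial Q$. The remaining 1-form is supported in the interior, so it is a finite sum of terms $f\,dg$ with $f$ and $g$ supported in the interior. All of this can be done smoothly in $z$.

To achieve equivariance, cover $S^5$ by finitely many invariant open sets on which the Hopf fibration has a section. Make the above choices along each section and extend them by the action. Then multiply both $f_i$ and $g_i$ by $\chi_j(z)$, where the $\chi_j$ are invariant cutoff functions subordinate to the cover with $\sum\chi_j^2=1$. The collection of all the resulting pairs satisfies \eqref{eq:sum}.

Define homogeneous functions $h_i$ by $h_i\,\omega^m=m\,df_i\wedge dg_i\wedge\omega^{m-1}$. By \eqref{eq:sum},
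\begin{equation*}
H:=\sum_i h_i=m\tau+Z\tau>0 .
\end{equation*}

Let $\Sigma$ be a closed surface of genus $N$ with an area form $\sigma$ of total area one. Choose $N$ disjoint one-holed tori in $\Sigma$ and a small disk $D$ disjoint from them. Take closed 1-forms $\zeta_i,\eta_i$ supported in the $i$-th torus with $\int\eta_i\wedge\zeta_i=1$. There are 1-forms $\gamma_i$ with $d\gamma_i=\sigma-\eta_i\wedge\zeta_i$. After adding exact forms, we may assume that near $D$ they all equal the same radial primitive of $\sigma$. On $Q\times\Sigma$ we set
\begin{equation*}
\Lambda=\lambda+\varepsilon\sum_i(f_i\zeta_i+g_i\eta_i)+\varepsilon^2\sum_i h_i\gamma_i .
\end{equation*}
Since the tori are disjoint, we obtain
\begin{align*}
\frac{(d\Lambda)^{m+1}}{m+1}
&=\varepsilon^2\sum_i\bigl(h_i\,\omega^m\wedge d\gamma_i+m\,\omega^{m-1}\wedge df_i\wedge dg_i\wedge\eta_i\wedge\zeta_i\bigr)+O(\varepsilon^3)\\
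&=\varepsilon^2H\,\omega^m\wedge\sigma+O(\varepsilon^3).
\end{align*}
We fix $\varepsilon>0$ so small that $d\Lambda$ is symplectic for all $z$. By homogeneity, the Liouville field of $\Lambda$ is $\partial_t$ near $\partial Q\times\Sigma$. Thus (1) and (2) hold over $\Sigma$.

It remains to arrange (3). Near $Q\times\partial D$ we have $\Lambda=\lambda+\delta He^\rho d\psi$ for a constant $\delta>0$. For odd $d$, a $d$-cycle is a commutator in the dihedral group, so $\Sigma-\Int D$ has a $d$-fold cover with connected boundary. Near that boundary, the pulled back form is $\lambda+\delta'He^\rho d\psi$, where $\delta'$ is $d$ times $\delta$. Take $d$ so large that $\delta'H>eK$ everywhere. Attach an external collar $[-1,0]\times S^1$ to the cover, and extend the form by
\begin{equation*}
\Lambda=\lambda+G\,d\psi,\qquad G=e^\rho\bigl((1-\chi(\rho))\,eK+\chi(\rho)\,\delta'H\bigr),
\end{equation*}
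where $\chi$ is non-decreasing, equals $0$ near $-1$, and equals $1$ near $0$. Then $\partial_\rho G>0$. Over this collar we have
\begin{align*}
(d\Lambda)^{m+1}&=(m+1)\,\partial_\rho G\;\omega^m\wedge d\rho\wedge d\psi,\\
\Lambda\wedge(d\Lambda)^m&=m\,\partial_\rho G\;\alpha\wedge(d\alpha)^{m-1}\wedge d\rho\wedge d\psi\quad\text{along }\partial Q .
\end{align*}
Hence (1) and (2) persist, and (3) holds after shifting $\rho$ by one.
\end{proof}

\subsection{Lefschetz fibrations retracting onto a Stein 4-manifold}
We next enlarge a Stein 4-manifold to a Lefschetz fibration with trivial boundary monodromy. As in \cite{EKKOS}, we cancel Dehn twists by commutators. To control the Chern class, we use framed surfaces.

The \textit{framed mapping class group} of a framed surface consists of the mapping classes relative to the boundary that preserve the framing, up to homotopy relative to the boundary.

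\begin{theorem}[Randal-Williams \cite{RW}]\label{thm:RW}
For a compact connected framed surface with non-empty boundary and sufficiently large genus, the framed mapping class group has abelianization $\mathbb{Z}/24$.
\end{theorem}

For a Lefschetz fibration $\pi\colon X\to S$, we put $T_\pi=\det TX\otimes\pi^*T^*S$. Away from the critical points, this complex line bundle is the tangent bundle of the fibers.

\begin{lemma}\label{lem:Lef}
Let $(F,\lambda)$ be a connected Stein domain of real dimension four. Then there is a Lefschetz fibration $\pi\colon X_0\to S_0$ with fiber $P$, where $P$ and $S_0$ have connected non-empty boundaries, with the following properties.
\begin{enumerate}
\item A neighborhood of $\partial X_0$ is identified with a neighborhood of $\partial(P\times S_0)$.
\item There is a 1-form $\Lambda_0$ such that $d\Lambda_0$ is a symplectic form compatible with the fibration. Near $\partial X_0$ it is the sum $\lambda_P+\beta$ of Liouville forms on $P$ and $S_0$.
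\item $F$ embeds into $\Int X_0$, and $\Lambda_0|_F$ is a constant positive multiple of $\lambda$.
\item There are a retraction $r\colon X_0\to F$ and an isomorphism $T_\pi\cong r^*\det TF$. Near $\partial X_0$ both are independent of the $S_0$-coordinate, and $r$ is constant near $\partial P\times S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{GP} (cf.\ \cite{AO}), $F$ is deformation equivalent to the total space of a Lefschetz fibration over the disk, whose fiber is a Liouville surface $P_0$ and whose vanishing cycles $c_1,\dots,c_l$ are exact. Put $L=\det TF$, so that $L|_{P_0}=TP_0$.

Form the double of $P_0$. In a disk in its second half, attach many handles and remove a smaller disk. Call the result $P$. Folding gives a map $\mu\colon P\to F$ that extends the inclusion of $P_0$. We may take $\mu$ to be constant near $\partial P$ and on a one-holed subsurface $R\subset\Int P$ of large genus disjoint from $P_0$. Since $H^2(P,P_0;\mathbb{Z})=0$, the identification $TP_0=L|_{P_0}$ extends to an isomorphism $TP\cong\mu^*L$.

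Let $R_j$ be a regular neighborhood of the union of $c_j$, $R$ and an arc joining them. The thimble of $c_j$ is a null-homotopy of $\mu|_{c_j}$. Using it, we homotope $\mu$ relative to $\partial P$ to a map $\mu_j$ that is constant on $R_j$. Carrying the isomorphism along the homotopy, we obtain a framing of $R_j$. The thimble is totally real, so its tangent planes trivialize $L$. Consequently $c_j$ has winding number zero, and the Dehn twist $t_{c_j}$ preserves the framing.

By Theorem~\ref{thm:RW}, $t_{c_j}^{24}$ is a product of commutators in the framed mapping class group of $R_j$. This relation defines a Lefschetz fibration $X_j\to S_j$ over a closed surface. It has fiber $P$ and 24 vanishing cycles equal to $c_j$, and it is a product outside $R_j$.

Define $r_j\colon X_j\to F$ by $\mu_j$ on $(P-R_j)\times S_j$, and as a constant on the rest. We claim that the isomorphism $T_\pi\cong r_j^*L$ on $(P-R_j)\times S_j$ extends over $X_j$. It extends over the regular fibers, because the monodromy preserves the class of the framing and the framings in a given class relative to $\partial R_j$ form a contractible space. It extends over the singular fibers because $c_j$ has winding number zero.

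Now take the fiber sum of $P\times D^2$ with $X_1,\dots,X_l$, and call it $X_0\to S_0$. Then (1) holds. The maps $\mu$ and $r_j$ and the homotopies between $\mu$ and $\mu_j$ assemble to a map $r\colon X_0\to F$ with $T_\pi\cong r^*L$.

Choose a disk $\Delta\subset S_0$ containing one critical value of each $X_j$, so that its vanishing cycles are $c_1,\dots,c_l$ in order. The subfibration over $\Delta$ with fiber $P_0$ is $F$. This is homotopy equivalent to the union of $P_0$ and the thimbles, on which $r$ is homotopic to the inclusion by construction. After a homotopy supported near $F$, we obtain (4).

Finally, extend the Liouville form of $P_0$ to a Liouville form $\lambda_P$ on $P$. Over a larger disk containing all the critical values, use the standard exact Lefschetz fibration (\cite{Se}), which is trivial outside $P_0$. The Liouville forms on $P$ that equal $\lambda_P$ near $\partial P$ form a convex set. Hence the 1-form extends over $X_0$ so that it is Liouville on the remaining fibers and equals $\lambda_P$ near $\partial X_0$. Add the pullback of a large Liouville form $\beta$ on $S_0$ for which $\Delta$ is a Liouville subdomain. This gives (2).

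The subfibration over $\Delta$ with fiber $P_0$ is then a Liouville domain deformation equivalent to $(F,\lambda)$. It therefore contains a rescaled exact copy of $(F,\lambda)$, isotopic to the whole subfibration (Proposition~11.8 in \cite{CE}). We take this copy as $F$, adjusting $r$ accordingly. Adding an exact form supported in the interior gives (3).
\end{proof}

\subsection{Liouville domains with two boundary components}

\begin{proposition}\label{prop:pair}
Let $(Y,\xi)$ be a closed connected contact 5-manifold. Then there are a closed 5-manifold $M$ and a Liouville form on $M\times[-w,w]$, for some $w>0$, with the following property. Between $(Y,\xi)$ and the contact manifold $Y_+=M\times\{w\}$, there is a stably complex bordism $U$ with a retraction $f\colon U\to Y$ such that $c_1(U)=f^*c_1(\xi)$.
\end{proposition}

\begin{proof}
Write $(Y,\xi)$ as a contact open book $(F,\varphi)$ with Stein page, and apply Lemma~\ref{lem:Lef}. After rescaling $\lambda$, we have $\Lambda_0|_F=\lambda$. Fix $w$ so large that $\lambda_\varphi\pm w\,d\theta$ are contact forms of signs $\pm$ on $T(F,\varphi)$. Let $A=[-w,w]\times S^1$ be the annulus with the Liouville form $s\,d\theta$ and the circle action rotating $\theta$.

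\smallskip
\textit{Step 1: a closed 4-manifold.}
Apply Lemma~\ref{lem:close} to $A$ and the constant family $s\,d\theta$, with $K$ determined by $\lambda_P|_{\partial P}$. We obtain a surface $S'$. Put $\widehat P=P\cup S'$. The forms given by the lemma extend $\lambda_P+s\,d\theta$ on $P\times A$ to an equivariant family $\{\lambda_z\}$ of Liouville forms on $Q=\widehat P\times A$.

Consider the forms $\Lambda_0+s\,d\theta$ on $X_0\times A$ and $\lambda_z+\beta$ on $S'\times S_0\times A$. They fit together, and they equal $\lambda_z+\beta$ near $Q\times\partial S_0$. Apply Lemma~\ref{lem:close} again, now to $Q$ and $\{\lambda_z\}$, with $K$ determined by $\beta|_{\partial S_0}$. We obtain a surface $S''$. The manifold
\begin{equation*}
X=X_0\cup(S'\times S_0)\cup(\widehat P\times S'')
\end{equation*}
is a closed Lefschetz fibration over $S=S_0\cup S''$. We have constructed an equivariant family $\{\Lambda_z\}$ of Liouville forms on $X\times A$. Each of them equals $\Lambda_0+s\,d\theta$ on $X_0\times A$ and restricts to $s\,d\theta$ on every $\{pt\}\times A$.

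The retraction $r$ extends over $X$, as a constant on $S'\times S$ and independently of the $S''$-coordinate on $\widehat P\times S''$. Give $X$ the almost complex structure of the fibration. By Lemma~\ref{lem:Lef}.(4), the class $c_1(X)-r^*c_1(F)$ is an integral combination of two classes. One is the pullback of the generator of $H^2(S)$. The other is the pullback of the generator of $H^2(S',\partial S')$ to $S'\times S$, extended by zero.

Collapsing $S''$ and $S'$ onto one handle each, we see that both classes are pulled back from 2-tori. Hence there are a smooth map $a\colon X\to T^4$ with $a(F)=0$ and a class $\kappa\in H^2(T^4;\mathbb{Z})$ such that
\begin{equation*}
c_1(X)=r^*c_1(F)+a^*\kappa .
\end{equation*}

\smallskip
\textit{Step 2: twisting the annulus.}
We remove the term $a^*\kappa$ by passing to a circle bundle of very small curvature. The use of large covers for this purpose follows Gromov-Lawson \cite{GL}. For an odd integer $k>0$, put
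\begin{equation*}
\widetilde X=\{(x,y)\in X\times T^4\mid a(x)=ky\}.
\end{equation*}
The first projection $q\colon\widetilde X\to X$ is a finite covering. With respect to a metric pulled back from $X$, the derivatives of the second projection $\tilde a$ are $O(1/k)$. We identify $F$ with $F\times\{0\}\subset\widetilde X$, so that $\tilde r=r\circ q$ is a retraction onto $F$. For $e=\tilde a^*\kappa$ we have
\begin{equation}\label{eq:c1}
c_1(\widetilde X)=\tilde r^*c_1(F)+k^2e .
\end{equation}

Regard $\{\Lambda_z\}$ as one 1-form $\Lambda$ on $X\times A\times S^5$ that vanishes in the $S^5$-directions. It is invariant under the diagonal circle action, and its value on the generator is $s$. If $\gamma$ is the connection form of the Hopf fibration, then $\Lambda-s\gamma$ descends to $X\times(A\times_{S^1}S^5)$.

Choose a smooth map $u\colon T^4\to\mathbb{CP}^2$ such that the pullback of the annulus bundle $A\times_{S^1}S^5$ has Euler class $\kappa$. Pulling back by $(q,u\circ\tilde a)$, we obtain a 1-form $\widetilde\Lambda$ on $M_0\times[-w,w]$, where $M_0\to\widetilde X$ is the circle bundle with Euler class $e$.

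Fix finitely many local sections of the Hopf fibration whose domains cover $\mathbb{CP}^2$. In the corresponding trivializations,
\begin{equation*}
\widetilde\Lambda=\Lambda_{z(x)}-s\,z^*\gamma,
\end{equation*}
where $z$ is a locally defined map from $\widetilde X$ to $S^5$ whose derivatives are $O(1/k)$. Thus, at each point, the 1-jet of $\widetilde\Lambda$ is within $O(1/k)$ of the 1-jet of some $\Lambda_z$. Being a Liouville form is an open condition on 1-jets, and $X\times A\times S^5$ is compact. So we can fix $k$ for which $\widetilde\Lambda$ is a Liouville form.

Since $\tilde a$ is constant on $F$, the bundle over $F$ is $F\times A$ with the form $\lambda+s\,d\theta$. We replace this part by $T(F,\varphi)\times[-w,w]$ with the form $\lambda_\varphi+s\,d\theta$. Its differential is symplectic, and by the choice of $w$ it is a positive contact form on both boundary faces. Writing $C=\widetilde X-\Int F$, we obtain a Liouville form on $M\times[-w,w]$, where
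\begin{equation*}
M=T(F,\varphi)\cup M_0|_C .
\end{equation*}

Over $T(F,\varphi)$, the complex tangent bundle of this domain is the sum of the tangent bundle of the pages and a trivial line spanned by $\partial_\theta$. Over $M_0|_C$, it is the sum of the pullback of $TC$ and the same line. To see this, note that $d\Lambda_z$ is a product on $X_0\times A$, and that elsewhere $TA\subset TQ$ are symplectic subbundles. Both descriptions are stable under the small perturbation above.

\smallskip
\textit{Step 3: the bordism.}
Let $E\to\widetilde X$ be the complex line bundle of $M_0$, trivialized over $F$. Attach the disk bundle of $E|_C$ to $Y\times[0,1]$ along the neighborhood $\partial F\times D^2$ of the binding in $Y\times\{1\}$. The result is a bordism $U$ from $Y$ to $M$. The complex structures $\xi\oplus\mathbb{C}$ and $TC\oplus E$ make $U$ almost complex. By the last paragraph of Step 2, $U$ induces on $M$ the stable complex structure of $Y_+$.

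Up to homotopy, $U$ is the union of $Y$ and $\widetilde X$ along the page $F$. Hence $\tilde r$ defines a retraction $f\colon U\to Y$. It also follows that a class in $H^2(U;\mathbb{Z})$ is determined by its restrictions to $Y$ and $\widetilde X$, because $F$ is a retract of $\widetilde X$.

Extend $E$ trivially over $Y\times[0,1]$, and let $\bar e\in H^2(U;\mathbb{Z})$ be the Chern class of the extension. The restriction of $TU$ to $\widetilde X$ is $T\widetilde X\oplus E$. So \eqref{eq:c1} gives
\begin{equation*}
c_1(U)=f^*c_1(\xi)+(k^2+1)\,\bar e .
\end{equation*}

The class $\bar e$ vanishes on $Y$. It also vanishes on $M$. Indeed, the tautological section of $E$ over $M_0|_C$ equals $\exp(i\theta)$ on $\partial F\times S^1$, and this function extends over $T(F,\varphi)$ without zeros.

Since $k$ is odd, we can twist the $\mathrm{Spin}^c$ structure of $U$ by $-\frac{k^2+1}{2}\,\bar e$. This does not change it on the boundary, and the new first Chern class is $f^*c_1(\xi)$. As $U$ is homotopy equivalent to a 5-complex, the new $\mathrm{Spin}^c$ structure defines the required stable complex structure.
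\end{proof}

We are now ready to prove Theorem~\ref{thm:fill}.

\begin{restateA}
Every almost contact structure $J$ on a closed connected 5-manifold $Y$ is homotopic to a strongly symplectically fillable contact structure. If $c_1(J)=0$, or if $c_1(J)\colon \pi_2(Y)\to\mathbb{Z}$ is surjective, then $J$ is homotopic to a Liouville fillable contact structure.
\end{restateA}

\begin{proof}
Represent $J$ by a contact structure (\cite{CPP}, \cite{BEM}) and apply Proposition~\ref{prop:pair}. Let $N=M\times[-w,w]$, with boundary $Y_+\sqcup Y_-$.

The stable bundle $TU-f^*\det J$ has trivial first Chern class, so it is classified by a map to $BSU$. Thus $TU$ is stably pulled back from $B=Y\times BSU$. The map $Y\to B$ is 2-connected, because $BSU$ is 3-connected. Theorem~\ref{thm:surgery} gives a Weinstein cobordism from $Y_+$ to $(Y,\xi)$, where $\xi$ is homotopic to $J$. We glue it to $N$ and cap off $Y_-$ by Theorem~\ref{thm:cap}. The result is a strong filling of $(Y,\xi)$.

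Suppose that $c_1(J)=0$. Then $c_1(Y_+)=0$, and hence $c_1(N)=0$. So $Y_-$ has an $SU$-structure. Since $\Omega_5^{SU}=0$, it bounds an $SU$-manifold $U_-$, which we map to $\{pt\}\times BSU\subset B$. Applying Theorem~\ref{thm:surgery} to $U\sqcup U_-$, we obtain a Weinstein cobordism from the whole of $\partial N$ to $Y$. Its union with $N$ is a Liouville filling.

Suppose finally that $c_1(J)$ is surjective on $\pi_2(Y)$. Then the natural map from $Y$ to $K(\pi_1(Y),1)\times BU$ is 2-connected. Since $\Omega^U_5=0$, the preceding argument applies with this space as $B$.
\end{proof}

\section{Tight contact structures in higher dimensions}\label{sec:tight}
In this section we prove Theorem~\ref{thm:tight}. We replace the disk factor near the binding by a one-holed torus. This produces a spinal open book in the sense of Lisi-Van Horn-Morris-Wendl \cite{LVW} (cf.\ \cite{Mo} for higher dimensions). The new point is to modify the binding in the same way, by induction on the dimension, while keeping control of the tangent bundle.

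Let $\Sigma$ be a one-holed torus, $D\subset\Int\Sigma$ a disk, and $\Sigma_0=\Sigma-\Int D$. We fix a Liouville form $\beta$ on $\Sigma$ that equals $\beta_0$ on $D$. We also fix a smooth retraction $\theta\colon\Sigma_0\to\partial D$ that is the angular coordinate on a collar of each boundary circle. Together with the identity of $D$, it defines a retraction $p\colon\Sigma\to D$. Since $H^2(\Sigma,D;\mathbb{Z})=0$, there is a complex isomorphism $T\Sigma\cong p^*TD$ equal to the identity over $D$. Finally, let $b\colon\Sigma\to\Sigma$ be a homotopy equivalence that is constant near $D$.

\begin{proposition}\label{prop:hyper}
For every closed contact manifold $(Y,\xi)$ of dimension $2n+1\geq1$, there is a Liouville cobordism $(V,\Lambda)$ from $Y$ to a manifold $Y'$ with the following properties.
\begin{enumerate}
\item There are a retraction $r\colon V\to Y$ and a complex isomorphism $TV\cong r^*(TV|_Y)$ equal to the identity over $Y$.
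\item There is a map $h$ from $V$ to the product $\Sigma^{n+1}$ of $n+1$ copies of $\Sigma$ that is constant near $Y$ and sends every closed Reeb orbit of $\Lambda|_{Y'}$ to a non-contractible loop.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $Y$ is connected. For $n=0$, take $V=\Sigma_0$, $r=\theta$ and $h=b$. Property (2) holds because $\partial\Sigma$ has infinite order in $\pi_1(\Sigma)$.

Let $n\geq1$, and write $Y$ as a contact open book $(F,\varphi)$. By induction, $\partial F$ is the concave end of a Liouville cobordism $C$ with maps $r_C$ and $h_C$ as in the statement. After rescaling $C$ and adding a collar, $F'=F\cup C$ is a Liouville domain. We still write $\lambda$ for its Liouville form, and we put $\alpha'=\lambda|_{\partial F'}$.

Let $V_0\to\Sigma_0$ be the pullback of $T(F,\varphi)$ by $\theta$, and set
\begin{equation*}
V=V_0\cup_{\partial F\times\Sigma_0}(C\times\Sigma).
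\end{equation*}
This manifold projects to $\Sigma$, with fiber $F'$ over $\Sigma_0$ and fiber $C$ over $\Int D$. Put $\Lambda=\lambda_\varphi+K\beta$ on $V_0$ and $\Lambda=\lambda+K\beta$ on $C\times\Sigma$. For large $K$, the form $d\Lambda$ is symplectic. Its Liouville field points into $V$ along
\begin{equation*}
T(F,\varphi)\cup(\partial F\times D),
\end{equation*}
and out of $V$ along
\begin{equation*}
T(F',\varphi)\cup(\partial F'\times\Sigma).
\end{equation*}
Near the corners, $\Lambda=e^t\alpha+K'e^\rho d\theta$, where $\alpha$ is a contact form on $\partial F$ or $\partial F'$ and $K'$ is a constant. We round the corners along monotone curves in the $(t,\rho)$-plane. The first hypersurface becomes the contact open book $Y$, and we call the second one $Y'$.

Define $r$ as the natural projection $V_0\to T(F,\varphi)$ on $V_0$, and as $r_C\times p\colon C\times\Sigma\to\partial F\times D$ on the rest. These maps agree on $\partial F\times\Sigma_0$ and define a retraction onto $Y$.

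The fibers are symplectic, so $TV$ is the complex direct sum of their tangent bundle and the pullback of $T\Sigma$. On $V_0$, the first summand is a pullback by $r$ by definition. On $C\times\Sigma$ we use the inductive isomorphism for $TC$. The two identifications agree along $\partial F\times\Sigma_0$, since the inductive one is the identity over $\partial F$. For the second summand we use $T\Sigma\cong p^*TD$. This proves (1).

Define $h=(h_1,h_2)\colon V\to\Sigma^n\times\Sigma$ as follows. The map $h_1$ is $h_C$ on $C\times\Sigma$ and is constant on $V_0$. The map $h_2$ is the projection to $\Sigma$ followed by $b$. If the rounding is small, then $h$ is constant near $Y$.

Consider the closed subset of $Y'$ that lies in $\partial F'\times\Sigma$. There the contact form is $\alpha'+K\beta$, whose Reeb field is that of $\alpha'$. So this subset is invariant. Its closed orbits have the form $\gamma\times\{pt\}$, and their images under $h_1$ are non-contractible by induction.

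The complement of this subset projects into a collar of $\partial\Sigma$. On it, $d\Lambda$ is symplectic on the level sets of $\theta$, so the Reeb field is transverse to them. A closed orbit in the complement therefore projects to a non-zero multiple of $\partial\Sigma$. Its image under $h_2$ is non-contractible, which proves (2).
\end{proof}

\begin{restateB}
Every almost contact structure on a closed connected manifold $Y$ of dimension $2n+1\geq 5$ is homotopic to a tight contact structure $\xi$. One can choose $\xi$ so that $(Y,\xi)$ and all of its finite covers have non-zero contact homology.
\end{restateB}

\begin{proof}
By \cite{BEM}, the given class contains a contact structure. Apply Proposition~\ref{prop:hyper} to it. By (1), the bordism $V$ satisfies the assumptions of Theorem~\ref{thm:surgery} with $B=Y$ and $f=r$. We thus obtain a Weinstein cobordism $W$ in the opposite direction, from $Y'$ to $(Y,\xi)$, where $\xi$ lies in the given class. By (2), $Y'$ has a contact form without contractible closed Reeb orbits. Lemma~\ref{lem:CH} shows that $CH(Y,\xi)\neq0$ and that $\xi$ is tight.

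The identity of $Y$ extends to a map $W\to Y$, so every finite cover of $Y$ extends to a finite cover of $W$. The concave end of this cover again has no contractible closed Reeb orbits. Hence Lemma~\ref{lem:CH} applies to it as well.
\end{proof}

\section{Examples}\label{sec:examples}
We conclude with some consequences. The first one contrasts with the finiteness of Chern classes for Stein 4-manifolds in \cite{Y}.

\begin{corollary}\label{cor:five}
Let $Y$ be a closed connected oriented 5-manifold. Every integral lift of $w_2(Y)$ is the first Chern class of a strongly fillable contact structure. In particular, $Y$ has such a structure if and only if $W_3(Y)=0$. If $Y$ is spin, then it is the boundary of a Liouville domain.
\end{corollary}

\begin{proof}
An integral lift of $w_2(Y)$ is the Chern class of a $\mathrm{Spin}^c$ structure, hence of a stable complex structure. On an odd-dimensional manifold, every stable complex structure comes from an almost contact structure. Now apply Theorem~\ref{thm:fill}, taking the lift $0$ in the spin case. Conversely, the Chern class of a contact structure is an integral lift of $w_2(Y)$.
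\end{proof}

Many of these manifolds have no Stein fillings, by the following well-known observation (cf.\ \cite{BCS1}).

\begin{proposition}\label{prop:notStein}
If the fundamental class of a closed connected 5-manifold $Y$ has non-zero image in $H_5(\pi_1(Y);\mathbb{Z})$, then no contact structure on $Y$ is Stein fillable.
\end{proposition}

\begin{proof}
A Stein filling is built on $Y$ from handles of index at least three. Hence the map $Y\to K(\pi_1(Y),1)$ extends over it, and the image of the fundamental class vanishes.
\end{proof}

Thus $T^5$, all other closed aspherical spin 5-manifolds, and the 5-dimensional lens spaces of odd order greater than one bound Liouville domains but no Stein domains. Likewise, each almost contact structure on $\mathbb{RP}^5$ is strongly fillable but not Stein fillable.

In higher dimensions, Bowden-Crowley-Stipsicz \cite{BCS1,BCS2} found homotopy spheres with no Stein fillable contact structures. They also found almost contact structures on $S^{8k-1}$, $k\geq2$, that are not Stein fillable. Theorem~\ref{thm:tight} provides tight contact structures in all these cases.

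Bowden-Gironella-Moreno-Zhou \cite{BGMZ} proved that, in dimension at least seven, an almost contact class containing a tight contact structure also contains one that is tight and not strongly fillable. Their hypothesis is now always satisfied.

\begin{corollary}
Every almost contact structure on a closed connected manifold of dimension at least seven is homotopic to a contact structure that is tight and not strongly fillable.
\end{corollary}

Our proof of Theorem~\ref{thm:fill} uses relations among Dehn twists on surfaces, and it does not settle the following.

\begin{question}
Is every almost contact structure on a closed manifold of dimension at least seven homotopic to a strongly fillable contact structure? In dimension five, can the filling always be chosen to be a Liouville domain?
\end{question}

\end{document}
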